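\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\def\pair|#1|{{\ll}#1{\gg}}

\begin{document}
\title{On the growth of groups associated to real quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We determine the growth type of the iterated monodromy group of every
  real, post-critically finite, non-renormalizable polynomial $z^2+c$. It
  is polynomial for $c=0$ and $c=-2$, exponential for $c=-1$, and
  intermediate in all other cases.

  This proves the real case of the conjecture that non-renormalizable
  quadratic polynomials with preperiodic critical point have groups of
  intermediate growth. It also shows that the torsion-free group of the
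  airplane polynomial has intermediate growth.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the word growth of iterated monodromy groups of
quadratic polynomials. Bartholdi and Grigorchuk~\cite{BG} studied the group
of $z^2-1$. They obtained its wreath recursion by lifting loops, argued by
induction on the length of the lifts, and related the action of the group
to the shape of the Julia set. Their group contains a free monoid, so it has
exponential growth; see also~\cite{GZ}. We use the same recursion, with
length measured along the Hubbard tree, and find that $z^2-1$ is an
exception.

Our result is the following.
\begin{thm}\label{thm:main}
  Let $f(z)=z^2+c$ be a real polynomial with finite critical orbit. Assume
  that $f$ is not renormalizable (Definition~\ref{defn:ren}) and that
  $c\notin\{0,-1,-2\}$. Then the iterated monodromy group $G$ of $f$ has
  intermediate growth. This holds
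  \begin{enumerate}
  \item if $0$ is strictly preperiodic (Proposition~\ref{prop:pre});
  \item if $0$ is periodic (Proposition~\ref{prop:per}).
  \end{enumerate}
  In particular, the group of the airplane polynomial, $c\approx-1.7549$,
  which is generated by
  \[a_1=\pair|a_3,1|(1,2),\quad a_2=\pair|a_1,1|,\quad a_3=\pair|1,a_2|,\]
  is a torsion-free group of intermediate growth.
\end{thm}
The parameters $0$ and $-2$ give $\Z$ and the infinite dihedral group, and
$-1$ gives the group of~\cite{BG}. The growth type is therefore known for
all real non-renormalizable parameters.

Bux and P\'erez~\cite{BuP} proved that the group of $z^2+i$ has intermediate
growth. It was then conjectured that the same holds whenever the critical
point of a quadratic polynomial is strictly preperiodic; the conjecture goes
back to them and to Nekrashevych. Tunings of $z^2-1$ give counterexamples,
so it is now stated for non-renormalizable polynomials; see Hlushchanka and
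Meyer~\cite{HM}, who also show that it fails in higher degree. As far as we
know, only a few individual quadratic examples had been
treated~\cite{BuP,DKS}. Part~(1) proves the conjecture for all real
parameters. We do not prove it for non-real ones.

In the periodic case, free monoids are known to arise from bounded Fatou
components that touch; see~\cite{HM}. The airplane is the first example in
which they do not touch. We know of no earlier determination of its growth,
and of no earlier hyperbolic polynomial whose group was shown to have
intermediate growth.

The reduction to words that the recursion does not shorten
(Proposition~\ref{prop:crit}) is a variant of criteria of Bartholdi and
Pochon~\cite{BaP} and Francoeur~\cite{Fr}, which go back to
Grigorchuk~\cite{Gr}. Counting crossings to bound growth is in the spirit of
the traverses of Bartholdi, Nekrashevych and Zheng~\cite{BNZ}. The recursion
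and torsion-freeness of the airplane group, and the weak branching used for
the lower bound, come from~\cite{BN}.

The new step is the description of the words that are not shortened. They
run back and forth along the Hubbard tree, and the recursion acts linearly
on the numbers of turns they make around the post-critical points. In the
preperiodic case this forces the relevant numbers to repeat periodically. In
the periodic case it averages them, and convexity shows that almost no
information survives.

\section{Coverings and Paths}
From now on $f$ is as in Theorem~\ref{thm:main}. Then $-2<c<-1$. Write
\[c_j=f^j(0),\qquad P=\{c_j:\,j\ge1\},\qquad N=|P|,\qquad T=[c_1,c_2].\]
We speak of the \emph{periodic case} if $0\in P$, and of the
\emph{preperiodic case} otherwise.

\subsection{The Hubbard tree}
We have $c_1<0<c_2<-c_1$. Hence $f(T)=T$ and $f^{-1}(T)=[c_1,-c_1]$, and
$c_3$ lies in the interior $T^\circ$ of $T$. The only preimage of $c_1$ is
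$0$, and the only preimage of $c_2$ in $T$ is $c_1$. So $f$ maps
$T^\circ\setminus\{0\}$ into $T^\circ$.

The points of $P\cap T^\circ$ are called \emph{inner}. The $N-1$ components
of $T\setminus P$ are the \emph{edges}. Since $c_3$ is inner, every edge has
an inner endpoint.

\begin{defn}\label{defn:ren}
  The map $f$ is \emph{renormalizable} if it permutes cyclically $p\ge2$
  non-degenerate closed intervals that have endpoints in $P$ and disjoint
  interiors, and one of which contains $0$.
\end{defn}
This is the usual notion, read on the Hubbard tree. In the periodic case,
the condition on the endpoints discards the trivial renormalization on the
basin of $0$.

\begin{lem}\label{lem:mix}
  There is $k_0\ge1$ such that, for every $k\ge k_0$, every edge $e$ and
  every $x\in T^\circ$, some $\xi\in e$ satisfies
  \[f^k(\xi)=x,\qquad \xi,f(\xi),\dots,f^{k-1}(\xi)\in T^\circ\setminus\{0\}.\]
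\end{lem}
\begin{proof}
  The image of a closed edge is a union of closed edges. Draw an arrow
  $e\to e'$ if $f(e)\supset e'$. Take a strongly connected component of this
  graph with no outgoing arrow, and let $d$ be its period. Let $U_i$, for
  $i\in\Z/d$, be the union of the closed edges in its $i$th cyclic class, so
  that $f(U_i)=U_{i+1}$. The connected components of the $U_i$ form a family
  of $p\ge d$ intervals with disjoint interiors, permuted cyclically by $f$.

  Suppose that none of them contains $0$. Then $f^{2p}$ is an increasing
  diffeomorphism of each, and has a fixed point with multiplier in $(0,1]$.
  This is impossible, because every cycle of $f$ that avoids $0$ is
  repelling~\cite[\S14]{Mi}. Since $f$ is not renormalizable, we get
  $p=d=1$. An invariant interval containing $0$ contains $T$. So the whole
  graph is strongly connected and aperiodic, and $f^k(\overline e)=T$ for
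  all $e$ and all large $k$.

  The polynomial $f^k-x$ then changes sign on $e$, so it has a zero
  $\xi\in e$ of odd order. This order is a local degree of $f^k$, hence a
  power of $2$, hence $1$. Thus $\xi,\dots,f^{k-1}(\xi)$ avoid $0$, and
  therefore stay in $T^\circ$.
\end{proof}

For the airplane we have $c_3=0$. The edges are $e_1=(c_1,0)$ and
$e_2=(0,c_2)$, and the arrows are $e_1\to e_1$, $e_1\to e_2$ and
$e_2\to e_1$. So the airplane is not renormalizable. The same holds for every
real parameter for which $0$ has odd prime period, because the period of a
renormalization is a proper divisor of that of $0$. A preperiodic example is
the real root $c\approx-1.8393$ of $c^3+c^2-c+1$, for which $c_5=c_3$.

\subsection{Paths}
Remove from $T$ a small disc around each point of $P$, and add the boundary
circles. The result is a graph $\Theta$, which is a deformation retract of
$\C\setminus P$. Its vertices are the real points of the circles. A
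\emph{path} is a concatenation of half circles and of \emph{segments}; there
is one segment in each edge.

A \emph{visit} to $p\in P$ is a maximal run of half circles around $p$. Its
\emph{label} is their number, counted positively anticlockwise. Between two
consecutive segments there is one visit, possibly empty. It is a \emph{pass}
if its label is odd, and a \emph{bounce} if its label is even. At $c_1$ and
$c_2$ there are no passes.

Lifting a path $w$ by the iterates of $f$ gives an isomorphism between the
trees of iterated preimages of its endpoints. We call it the
\emph{monodromy} of $w$. The group $G$ consists of the monodromies of the
loops at a fixed vertex.

In the preperiodic case the iterates of $f$ have local degree at most $2$.
Two full turns around a point of $P$ then have trivial monodromy, and we read
labels modulo $4$. Let $\Pi$ be the fundamental groupoid of $\Theta$ on its
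vertices, taken modulo these double turns in the preperiodic case.

Every element of $\Pi$ has a unique \emph{reduced} representative, in which
each visit is given by its label and no bounce has label $0$. It is obtained
from any representative by repeatedly deleting a bounce of label $0$ with its
two segments, and adding the labels of the visits that become adjacent.

Collapsing each disc to its centre turns a path into a path in $T$, its
\emph{shadow}. We use the following counts.
\begin{itemize}
\item $E(w)$ is the number of segments of $w$.
\item $R(w)$ is the sum of the absolute values of the labels in the periodic
  case, and is $0$ in the preperiodic case.
\item $n_x(w)$, for $x\in T^\circ$, is the number of times the shadow goes
  from one side of $x$ to the other. For $x\in P$ it is the number of passes
  at $x$.
\item $B(w)$ is the number of bounces at inner points.
\end{itemize}
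Reduction does not increase $E$, $R$ or $n_x$. For an element of $\Pi$, all
counts refer to the reduced representative. We set
\[\|w\|=E(w)+R(w).\]
This norm is subadditive, and its balls are finite.

\subsection{Recursion}
Join each preimage of each vertex of $\Theta$ to a vertex of $\Theta$ by a
fixed path in $\C\setminus P$. The two lifts of $w\in\Pi$ by $f$, completed
at both ends by these paths, are elements $w_0,w_1$ of $\Pi$, called the
\emph{sections} of $w$. In the preperiodic case they are well defined,
because a double turn lifts either to a double turn or to a single turn
around $0\notin P$. Iterating gives the sections $w_v$ of level $k$, for
$v\in\{0,1\}^k$.

The symbol $O(1)$ denotes a bound that may depend on $f$ and on the levels
under consideration, but not on the path. As for any wreath recursion, the
following two facts hold.
\begin{itemize}
\item The level-$k$ sections of $uw$ are products of a section of $u$ and a
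  section of $w$, each of these being used once.
\item The monodromies of the level-$k$ sections of $w$ determine the
  monodromy of $w$ up to $O(1)$ choices.
\end{itemize}

The sections are easy to read off. The graph $f^{-1}(\Theta)$ is a chain of
closed curves around the points of $f^{-1}(P)$, strung along $[c_1,-c_1]$.
The two lifts of $w$ move symmetrically about $0$. A visit to $p\ne c_1$ with
label $m$ lifts to visits to $\pm\sqrt{p-c}$, both with label $m$. A bounce at
$c_1$ with label $2z$ lifts to two visits to $0$, both with label $z$; the
lifts change sides exactly when $z$ is odd. To obtain the sections, forget
the visits to points outside $P$, add the connecting paths, and reduce.

\begin{lem}\label{lem:one}
  Let $w$ be a path, not necessarily reduced, and let $\omega$ be the number
  of its bounces at $c_1$ with label $\equiv2\pmod 4$. Then
  \begin{enumerate}
  \item $R(w_0)+R(w_1)\le R(w)+O(1)$;
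  \item $n_x(w_0)+n_x(w_1)\le n_{f(x)}(w)+O(1)$, uniformly in
    $x\in T^\circ\setminus\{0\}$;
  \item $n_0(w_0)+n_0(w_1)\le2\omega+O(1)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  In the periodic case $f$ permutes $P$. A visit to $p\ne c_1$ therefore
  gives only one visit to a point of $P$, with the same label. A visit to
  $c_1$ gives two visits to $0$, with half the label. This proves~(1).

  The crossings of $x\ne0$ by the two lifted shadows correspond bijectively
  to the crossings of $f(x)$ by the shadow of $w$. The lifted shadows cross
  $0$ exactly at the bounces counted by $\omega$. Forgetting visits and
  reducing create no crossings, and the ends of the path contribute $O(1)$.
  This proves~(2) and~(3).
\end{proof}

\section{Contraction}
We show that the recursion does not increase the total norm, up to an
additive constant, and that every bounce at an inner point decreases it.

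\begin{prop}\label{prop:contr}
  For every $k\ge k_0$ there is $C_k\ge0$ such that, for all $w\in\Pi$ and
  $x\in T^\circ$,
  \begin{align}
    \sum_{|v|=k}R(w_v)&\le R(w)+C_k,\label{eq:R}\\
    \sum_{|v|=k}E(w_v)&\le (N-1)\,n_x(w)+C_k,\label{eq:cross}\\
    \sum_{|v|=k}E(w_v)&\le E(w)-B(w)+C_k.\label{eq:bounce}
  \end{align}
\end{prop}
\begin{proof}
  Iterating Lemma~\ref{lem:one}(1) gives~\eqref{eq:R}. For each edge $e$,
  choose $\xi\in e$ by Lemma~\ref{lem:mix}, and apply Lemma~\ref{lem:one}(2)
  along its orbit. This gives $\sum_vn_\xi(w_v)\le n_x(w)+O(1)$. Now $n_\xi$
  counts the uses of the segment in $e$, so summing over the edges
  gives~\eqref{eq:cross}.

  Let $\mu$ be the minimum of $n_p(w)$ over the inner points $p$. If $p$ is
  an inner endpoint of $e$, let $b(e,p)$ be the number of bounces at $p$
  entered through $e$. The segment in $e$ is used at least $n_p(w)+2b(e,p)$
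  times. Since $e$ has one or two inner endpoints, it is used at least
  $\mu+\sum_pb(e,p)$ times. Hence $E(w)\ge(N-1)\mu+B(w)$,
  and~\eqref{eq:bounce} follows from~\eqref{eq:cross}.
\end{proof}

For $k\ge k_0$ define the \emph{loss} of $w\in\Pi$ by
\[\lambda_k(w)=E(w)-\sum_{|v|=k}E(w_v),\]
and call $w$ \emph{$k$-tight} if $\lambda_k(w)\le3C_k+1$.

Let $\gamma(n)$ be the number of monodromies of elements of norm at most
$n$. This function is submultiplicative, so
$h=\lim\frac1n\log\gamma(n)$ exists. If $h=0$, then $G$ has subexponential
growth.

\begin{prop}\label{prop:crit}
  Let $k\ge k_0$ and $\delta>0$. If the $k$-tight elements of norm at most
  $m$ have $O(e^{\delta m})$ monodromies, then $h\le\delta$.
\end{prop}
\begin{proof}
  Suppose that $\delta<\delta'<h$. Fix $m$ so large that the tight elements
  of norm at most $m$ have at most $e^{\delta'm}$ monodromies. Let $w$ be a
  reduced path with $\|w\|\le n$. Cut it into $r=\lceil n/m\rceil$ subpaths
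  of norm at most $m$, some possibly trivial. Let $j$ be the number of those
  that are not tight, and let $\varepsilon>0$ be small.

  The paths with $j\le\varepsilon r$ have at most
  \[\sum_{i\le\varepsilon r}\binom ri\,\gamma(m)^{\varepsilon r}e^{\delta'mr}\]
  monodromies. We fix $\varepsilon$ so that this is $O(e^{h'n})$ for some
  $h'<h$.

  Suppose now that $j>\varepsilon r$. A subpath $u$ that is not tight
  satisfies $\sum_v\|u_v\|\le\|u\|-2C_k-1$, by~\eqref{eq:R}. The rest of $w$
  consists of at most $j+1$ maximal subpaths $u$. Each satisfies
  $\sum_v\|u_v\|\le\|u\|+2C_k$, by~\eqref{eq:R} and~\eqref{eq:bounce}.
  Therefore
  \[\sum_{|v|=k}\|w_v\|\le\|w\|-j+2C_k\le(1-\varepsilon/m)\,n+2C_k.\]
  There are polynomially many ways of distributing this norm among the $2^k$
  sections. So these paths have at most
  $\exp\big(h(1-\varepsilon/m)n+o(n)\big)$ monodromies. The two estimates
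  together contradict the definition of $h$.
\end{proof}

\section{Zigzags}
We now describe the tight elements. A \emph{round} is a path that
\begin{itemize}
\item starts at the right-hand vertex of the circle around $c_1$, and turns
  around $c_1$ with label $2z$;
\item runs to $c_2$, passing each inner point $p$ with an odd label $x_p^+$;
\item turns around $c_2$ with label $2y$;
\item runs back, passing each inner point $p$ with an odd label $x_p^-$.
\end{itemize}
It has $2(N-1)$ segments. A \emph{zigzag} is a concatenation of rounds,
numbered $t=1,\dots,\rho$. It is given by its \emph{array}
\[A(t)=\big(z(t),\,y(t),\,x_p^+(t),\,x_p^-(t)\big).\]
We allow $y$ and $z$ to vanish, so a zigzag need not be reduced. In the
preperiodic case $x_p^\pm\in\{\pm1\}\subset\Z/4$ and $y,z\in\Z/2$.

A path is \emph{short} if it has $O(1)$ segments. The number of short
reduced paths of norm $O(m)$ is bounded by a polynomial in $m$. Sections of
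short paths are short.

Let $A$ be an array in which all $z(t)$ are odd. For $s\ge1$ we define an
array $A'=\partial_sA$, on $1\le t\le\rho-2s$, by
\begin{equation}\label{eq:ends}
  z'(t)=y(t),\qquad 2y'(t)=x^+_{c_3}(t+s)+x^-_{c_3}(t+s)
\end{equation}
and, for inner points $q$,
\begin{equation}\label{eq:inner}
  \big(x'^+_q(t),\,x'^-_q(t)\big)=
  \begin{cases}
    \big(x^-_{f(q)}(t),\ x^+_{f(q)}(t+2s)\big)&\text{if }q<0,\\
    \big(z(t+s),\ z(t+2s)\big)&\text{if }q=0,\\
    \big(x^+_{f(q)}(t+s),\ x^-_{f(q)}(t+s)\big)&\text{if }q>0.
  \end{cases}
\end{equation}
The middle line occurs only in the periodic case.

Put $A^{(0)}=A$ and $A^{(j+1)}=\partial_{2^j}A^{(j)}$. We call the zigzag
\emph{$K$-regular} if, successively for $j=0,\dots,K-1$, all entries
$z^{(j)}(t)$ are odd. In that case $A^{(K)}$ is defined, on
$1\le t\le\rho-2^{K+1}+2$.

\begin{lem}\label{lem:array}
  Let $w$ be a $K$-regular zigzag. Up to a short path at each end, its
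  sections of level $K$ are the $2^K$ zigzags obtained by reading $A^{(K)}$
  along the residue classes of $t$ modulo $2^K$. These short paths have
  norm $O(1+\sigma)$, where $\sigma$ is the value of $R$ on the path $w$.
\end{lem}
\begin{proof}
  Take first $K=1$. Since every $z(t)$ is odd, the two lifts change sides at
  the start of each round. Follow the lift that is to the left of $0$ during
  round $t$, and recall that $f$ is decreasing there.

  This lift turns around $c_1$ with label $2y(t)$. It then moves right,
  passing each inner $q<0$ with label $x^-_{f(q)}(t)$, and crosses $0$ with
  label $z(t+1)$. During round $t+1$ it goes out to $-c_1$ and back, passing
  each $q\in P\cap(0,c_2]$ with labels $x^\pm_{f(q)}(t+1)$. There is no point
  of $P$ beyond $c_2$, so its two visits to $c_2$ merge into one bounce, with
  label $x^+_{c_3}(t+1)+x^-_{c_3}(t+1)$. Finally it crosses $0$ with label
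  $z(t+2)$ and moves left, passing each inner $q<0$ with label
  $x^+_{f(q)}(t+2)$.

  This is the round $\partial_1A(t)$, and the next round of the same lift is
  $\partial_1A(t+2)$. The general case follows by induction, since
  consecutive rounds of a section of level $j$ have indices differing by
  $2^j$. The short paths at the ends are made of connecting paths and of
  lifts of parts of $O(1)$ rounds, which gives the bound on their norm.
\end{proof}

\begin{prop}\label{prop:tight}
  Let $K\ge0$ and $k=k_0+K$. Every reduced $k$-tight path is a concatenation
  of $O(1)$ subpaths, each of which is short or a $K$-regular zigzag.
\end{prop}
\begin{proof}
  Let $w$ be reduced and $k$-tight. The loss is superadditive when a reduced
  path is cut into subpaths, and is at least $-C_k$ by~\eqref{eq:bounce}. So
  every subpath of $w$ has loss $O(1)$.

  By~\eqref{eq:bounce} we also have $B(w)=O(1)$. Between two bounces at inner
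  points, $w$ runs back and forth between $c_1$ and $c_2$. Hence $w$ is a
  concatenation of $O(1)$ short paths and zigzags. Every zigzag is
  $0$-regular.

  Now let $j<K$, and let $u$ be a subpath of $w$ that is a $j$-regular
  zigzag with $\rho$ rounds. Let $\omega$ be the number of $t$ for which
  $z^{(j)}(t)$ is odd. Lemmas~\ref{lem:array} and~\ref{lem:one}(3) give
  \[\sum_{|v|=j+1}n_0(u_v)\le2\omega+O(1).\]
  Apply~\eqref{eq:cross} to these sections, with $x=0$ and at level
  $k-j-1\ge k_0$. We get
  \[\sum_{|v|=k}E(u_v)\le2(N-1)\omega+O(1).\]
  On the other hand $E(u)=2(N-1)\rho$ and $\lambda_k(u)=O(1)$. So
  $z^{(j)}(t)$ is even for only $O(1)$ values of $t$.

  Set aside the rounds with these indices as short paths. The remaining
  $O(1)$ zigzags are $(j+1)$-regular, because their arrays of level $j$ are
  restrictions of that of $u$. The claim follows by induction on $j$.
\end{proof}

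\section{Growth}
It remains to count the arrays $A^{(K)}$ of $K$-regular zigzags. We first
record how~\eqref{eq:inner} shifts indices. Suppose that
\[x_{f(q)}^{(j)+}(t)=\alpha(t+s^+),\qquad x_{f(q)}^{(j)-}(t)=\beta(t+s^-)\]
for two sequences $\alpha,\beta$, where $q\ne0$ is inner. Call $d=s^--s^+$
the \emph{lag} of this pair. Then $x_q^{(j+1)+}$ and $x_q^{(j+1)-}$ are
again translates of $\alpha$ and $\beta$, in one order or the other. Their
lag is
\begin{equation}\label{eq:lag}
  d\quad\text{if }q>0,\qquad\qquad 2^{j+1}-d\quad\text{if }q<0.
\end{equation}

\begin{prop}\label{prop:pre}
  In the preperiodic case there is $K$ such that, for each $\rho$, the
  $K$-regular zigzags with $\rho$ rounds give only $O(1)$ arrays $A^{(K)}$.
\end{prop}
\begin{proof}
  Here $f$ maps inner points to inner points, and the sequences
  $x_q^{(j)\pm}$ are translates of $x^+_p$ and $x^-_p$ for $p=f^j(q)$. So if
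  $K\ge N+2$, then $A^{(K)}$ is determined by the sequences $x_p^\pm$ with
  $p$ periodic.

  Let $d_j(q)$ be the lag of the pair $x_q^{(j)\pm}$. We have $d_0(q)=0$.
  By~\eqref{eq:lag} and induction, $0\le d_j(q)\le2^j$, and
  $d_{j+1}(q)\ge2^j$ if $q<0$. Since $f(x)<x$ on $[0,c_2]$ and the orbit of
  $c_3$ is finite and avoids $0$, there is a least $a\ge0$ with $f^a(c_3)<0$.
  For $j>a$ we obtain
  \[d_j(c_3)=d_{j-a}\big(f^a(c_3)\big)\ge2^{j-a-1}.\]
  For each periodic $p\in P$ we can therefore choose $j,j'$ with
  $f^j(c_3)=f^{j'}(c_3)=p$ and $d_j(c_3)\ne d_{j'}(c_3)$. Take $K\ge N+2$
  larger than all the numbers $j+2$ and $j'+2$ so chosen.

  In a $K$-regular zigzag the sequence $y^{(j+1)}=z^{(j+2)}$ is odd. Two
  elements of $\{\pm1\}\subset\Z/4$ have sum $2$ only if they are equal. So
  \eqref{eq:ends} gives $x_{c_3}^{(j)+}(t)=x_{c_3}^{(j)-}(t)$, except for $t$
  within $O(1)$ of the ends. The same holds for $j'$. Away from the ends we
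  thus have
  \[x_p^+(t)=x_p^-(t+\Delta)=x_p^-(t+\Delta'),\]
  where $|\Delta|=d_j(c_3)$ and $|\Delta'|=d_{j'}(c_3)$. Hence $x_p^+$ and
  $x_p^-$ are periodic away from the ends, with period
  $|\Delta-\Delta'|\ne0$. They are determined by $O(1)$ of their entries.
\end{proof}

\begin{prop}\label{prop:per}
  In the periodic case, for every $\delta>0$ there is $K$ such that the
  reduced $K$-regular zigzags of norm at most $m$ give $O(e^{\delta m})$
  arrays $A^{(K)}$.
\end{prop}
\begin{proof}
  Here $c_N=0$. By~\eqref{eq:ends} and~\eqref{eq:inner}, the entries of
  $z^{(j)}$ reappear successively in
  \[x_{c_N}^{(j+1)\pm},\quad x_{c_{N-1}}^{(j+2)\pm},\quad\dots,\quad
    x_{c_3}^{(j+N-2)\pm}.\]
  The last two sequences are then averaged to give $y^{(j+N-1)}$, which
  becomes $z^{(j+N)}$. The first pair in the list has lag $2^j$.
  By~\eqref{eq:lag}, all later lags are odd multiples of $2^j$, and so are
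  non-zero. Therefore
  \begin{equation}\label{eq:avg}
    z^{(j+N)}(t)=\tfrac12\big(z^{(j)}(t+s_j)+z^{(j)}(t+s_j')\big),
  \end{equation}
  with integers $0\le s_j<s_j'$ that depend only on $f$ and $j$.

  The same list shows that $A^{(K)}$ is determined by the $z^{(j)}$ with
  $K-N<j\le K$, provided $K\ge N$. In view of~\eqref{eq:avg}, it suffices to
  specify one sequence $z^{(j)}$, with $j\le K$, in each residue class of $j$
  modulo $N$.

  We have $\rho\le m$, and we claim that
  \begin{equation}\label{eq:l1}
    \sum_t|z^{(j)}(t)|\le m\quad\text{for all }j\le K.
  \end{equation}
  Indeed $z^{(0)}=z$ and $z^{(1)}=y$. For $2\le j<N$, the sequence $z^{(j)}$
  is the mean of translates of $x^+_{c_{j+1}}$ and $x^-_{c_{j+1}}$. Larger
  values of $j$ follow from~\eqref{eq:avg}.

  Consider the strictly convex function $\varphi(x)=\sqrt{1+x^2}$, and set
  \[F_j=\sum_t\varphi\big(z^{(j)}(t)\big),\qquad
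    D(a,b)=\frac{\varphi(a)+\varphi(b)}2-\varphi\Big(\frac{a+b}2\Big)\ge0.\]
  Then $0\le F_j\le2m$, and~\eqref{eq:avg} gives
  \[\sum_tD\big(z^{(j)}(t+s_j),\,z^{(j)}(t+s_j')\big)\le F_j-F_{j+N},\]
  where $t$ runs over the domain of $z^{(j+N)}$.

  Fix a small $\varepsilon>0$, and put $M=4/\varepsilon$. Let $\kappa>0$ be
  the minimum of $D(a,b)$ over distinct integers $a,b\in[-M,M]$. Take an
  integer $L\ge4/(\kappa\varepsilon)$, and set $K=(L+1)N$. Each residue class
  modulo $N$ contains some $j<LN$ with $F_j-F_{j+N}\le2m/L$. For such a $j$,
  the number of $t$ with
  \[z^{(j)}(t+s_j')\ne z^{(j)}(t+s_j)\]
  is at most $2m/M+2m/(L\kappa)\le\varepsilon m$. Here the first term
  accounts, by~\eqref{eq:l1}, for the $t$ at which one of the two entries
  exceeds $M$ in absolute value.

  Thus all but $\varepsilon m+O(1)$ entries of $z^{(j)}$ repeat the entry
  $s_j'-s_j$ places earlier. The sequence is determined by $\rho$, $j$, and
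  the positions and values of the exceptional entries. The absolute values
  of these entries add up to at most $m$. With
  $r=\lfloor\varepsilon m\rfloor+O(1)$, the number of choices is at most
  \[O(m)\sum_{i\le r}\binom mi\,2^i\binom{m+i}i\le
    \exp\big(\eta(\varepsilon)m+o(m)\big),\]
  where $\eta(\varepsilon)\to0$ as $\varepsilon\to0$. There are $N$ residue
  classes, so it suffices to take $N\eta(\varepsilon)<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\delta>0$. Take $K$ from Proposition~\ref{prop:pre}
  or~\ref{prop:per}, and put $k=k_0+K$. By Lemma~\ref{lem:array}, the
  monodromy of a reduced $K$-regular zigzag of norm at most $m$ is determined
  by $A^{(K)}$ up to polynomially many choices. So these zigzags have
  $O(e^{2\delta m})$ monodromies.

  By Proposition~\ref{prop:tight}, a $k$-tight element of norm at most $m$ is
  a product of $O(1)$ such zigzags and short paths, whose norms add up to at
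  most $m$. So the $k$-tight elements have $O(e^{3\delta m})$ monodromies,
  and Proposition~\ref{prop:crit} gives $h\le3\delta$. Hence $h=0$, and $G$
  has subexponential growth.

  By~\cite{BN}, the iterated monodromy group of a post-critically finite
  polynomial $z^2+c$ is weakly branch if $c\notin\{0,-2\}$, and is
  torsion-free if $0$ is periodic. A weakly branch group satisfies no
  law~\cite{Ab}, so $G$ is not virtually nilpotent. By Gromov's
  theorem~\cite{Gro}, its growth is not polynomial.
\end{proof}

For $z^2-1$ the Hubbard tree is a single edge with no inner point. There is
then no constraint like~\eqref{eq:cross} with $x=0$, and nothing forces the
labels $z(t)$ to be odd. For non-real parameters the Hubbard tree has branch
points, and a tight path may visit the branches in varying orders. Our
argument does not control these choices.

\end{document}
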